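\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\fib}{\operatorname{fib}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Higher Hida theory via primitive comparison]{Higher Hida theory for all Shimura varieties via primitive comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
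We construct higher Hida complexes for an arbitrary Shimura variety, at any prime where the group is quasi-split. These are finitely many perfect complexes over the Iwasawa algebra whose specializations compute the ordinary coherent cohomology of automorphic vector bundles, in every degree and in both regular and singular weight. No integral model of the variety is used. The complexes are ordinary parts of \'etale cohomology with supports along Bruhat cells. They satisfy a primitive comparison theorem, and integrality of $U_p$ singles out one term of their Hodge--Tate decomposition.
\end{abstract}

\maketitle

\section{Introduction and proof of the control theorem}

Let $(G,\mathsf X)$ be any Shimura datum, of dimension $d$, and let $p$ be any prime such that $G_{\Q_p}$ is quasi-split. Fix a neat tame level $K^p$, a Borel subgroup $B=TN$ of $G_{\Q_p}$, and an embedding of the reflex field in $C=\mathbb C_p$. Normalize $v(p)=1$. Over $C$, let $P\supset B$ be the parabolic for which $G/P$ is the target of the Hodge--Tate period map, and let $M\supset T$ be its Levi. Write $\Phi_M^+\subset\Phi^+$ for the absolute positive roots, $W$ for the absolute Weyl group, and
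\[ W^M=\{w\in W: w\Phi_M^+\subset\Phi^+\},\qquad \Psi=\Phi_M^+\cup-(\Phi^+\setminus\Phi_M^+). \]
Let $\rho$ and $\delta$ be the half sums of $\Phi^+$ and of $\Psi$.

As usual, $Z_s$ is the smallest subtorus of $Z(G)$ such that $Z(G)^\circ/Z_s$ has equal split ranks over $\Q$ and $\mathbb R$. Let $T_0$ be the maximal compact subgroup of $T(\Q_p)$, let $T_0^c$ be its image in $(T/Z_s)(\Q_p)$, and put $\Lambda=\Z_p[[T_0^c]]$. A \emph{weight} is an algebraic character of $(T/Z_s)_C$, and a \emph{nebentypus} is a finite order character $T_0^c\to C^\times$. A weight $\nu$ and a nebentypus $\chi$ define a homomorphism $\nu\chi:\Lambda\to C$.

For $K\subset G(\Q_p)$ compact open, let $X_K/C$ be a toroidal compactification of the Shimura variety of level $K^pK$, with boundary $D$. For an $M$-antidominant weight $\kappa$, let $\cV_\kappa$ be the canonical extension of the automorphic bundle attached to the irreducible representation of $M$ of \emph{lowest} weight $\kappa$. We have admissible smooth representations of $G(\Q_p)$
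\[ H^i(\kappa)=\varinjlim_K H^i(X_K,\cV_\kappa),\qquad H^i_\cusp(\kappa)=\varinjlim_K H^i(X_K,\cV_\kappa(-D)). \]
Choose a complement $\Gamma$ to $T_0$ in $T(\Q_p)$. Let $\Gamma^+$ consist of the $s\in\Gamma$ with $v(\alpha(s))\geq0$ for all $\alpha\in\Phi^+$, and fix $t\in\Gamma^+$ with all $v(\alpha(t))\geq1$. In \S\ref{ss.choices} we recall the analogs $K_m$ of $\Gamma_0(p^m)$. For large $m$, a nebentypus $\chi$ is a character of $K_m$, and the operators $U_s=[K_msK_m]$, $s\in\Gamma^+$, act on $(H^i(\kappa)\otimes\chi)^{K_m}$. We abbreviate $U=U_t$. Finally, set
\[ \nu_w(\kappa)=w(\kappa-\delta)+\rho,\qquad W(\kappa)=\{w\in W: w(\kappa-\delta)\textrm{ is antidominant}\}. \]
Since $\kappa-\delta$ is strictly $M$-antidominant, $W(\kappa)\subset W^M$. It has one element exactly when $\kappa-\delta$ is regular. The weight $\nu(\kappa):=\nu_w(\kappa)$ is the same for all $w\in W(\kappa)$.

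The \emph{ordinary part} $H^i(\kappa,\chi)^\ord$ is the sum of the generalized eigenspaces of $U$ in $(H^i(\kappa)\otimes\chi)^{K_m}$ for eigenvalues of valuation $v(\nu(\kappa)(t))$. It does not depend on $m\gg0$. Let $\cH$ be the tensor product of the prime-to-$p$ Hecke algebra with $\Z_p[\Gamma^+]$. It acts on the ordinary part, with $s\in\Gamma^+$ acting by $\nu(\kappa)(s)^{-1}U_s$. The same definitions apply to cuspidal cohomology. We prove:

\begin{theorem}[Control theorem]\label{thm.main}
For $w\in W^M$ there are perfect complexes of $\Lambda$-modules $\bM_w$ and $\bM_{w,\cusp}$, with actions of $\cH$ in the derived category, with the following property. For every $M$-antidominant weight $\kappa$ and every nebentypus $\chi$ there is an $\cH$-equivariant spectral sequence
\[ E_1^{a,b}=\bigoplus_{w\in W(\kappa),\ \ell(w)=a}H^{a+b}\bigl(\bM_w\otimes^L_{\Lambda,\nu(\kappa)\chi}C\bigr)\ \Longrightarrow\ H^{a+b}(\kappa,\chi)^\ord. \]
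In particular, if $\kappa-\delta$ is regular and $W(\kappa)=\{w\}$, then for all $i$
\[ H^i\bigl(\bM_w\otimes^L_{\Lambda,\nu(\kappa)\chi}C\bigr)\cong H^i(\kappa,\chi)^\ord. \]
The same holds for $\bM_{w,\cusp}$ and $H^i_\cusp(\kappa,\chi)^\ord$.
\end{theorem}

The isomorphism describes the specialization of $\bM_w$ at $\nu\chi$ for every antidominant $\nu$: take $\kappa=w^{-1}(\nu-\rho)+\delta$. A perfect complex has fibers of bounded dimension, and its endomorphism ring is finite over $\Lambda$. We therefore obtain:

\begin{corollary}
The dimensions of $H^i(\kappa,\chi)^\ord$ and $H^i_\cusp(\kappa,\chi)^\ord$ are bounded independently of $\kappa$ and $\chi$. All eigensystems of $\Gamma^+$ and the spherical Hecke operators in these spaces, including those of singular weight, are points of a single finite $\Lambda$-algebra.
\end{corollary}

In degree zero, interpolation of this kind goes back to Hida \cite{hida}; see \cite{brasca-rosso,zhang} for versions over the $\mu$-ordinary locus. In higher degree it was introduced by Pilloni \cite{pilloni} for $\mathrm{GSp}_4$ and developed in \cite{bcgp1,lpsz}. Boxer--Pilloni constructed the complexes for modular curves \cite{bp-curve} and Siegel varieties \cite{bp-siegel}. There are also constructions for Hilbert modular varieties at totally split primes \cite{grossi} and for Picard surfaces \cite{nguyen,oh}. These works rest on integral models and Igusa towers. For data of abelian type, higher Coleman theory \cite{bp-coleman} gives families over the rigid analytic weight space, but no $\Lambda$-structure. Theorem~\ref{thm.main} imposes no condition on the type of the datum, on compactness, on ramification at $p$, or on the ordinary locus. The quasi-split hypothesis is the one already needed in \cite{bp-coleman} to have families over all of weight space. On the other hand, the Siegel theory includes vanishing results that we do not address (see Remark~\ref{rem.limits}).

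We deduce the theorem from a statement about one Bruhat cell at a time. Let $Y_K\to X_K$ be the bundle of full flags of $M$. It carries a line bundle $\cL_\eta$ for every weight $\eta$, and at infinite level it has a period map to $G/B$. For $w\in W$ we define in \S\ref{ss.U} groups $H^i_w(\eta,\chi)$: the cohomology of $\cL_\eta\otimes\chi$, overconvergent around $BwB/B$ and compactly supported along it, with $U$ inverted. As in \cite{bp-coleman}, the Bruhat stratification gives a spectral sequence
\begin{equation}\label{eq.bruhat}
E_1^{a,b}=\bigoplus_{w\in W,\ \ell(w)=a}H_w^{a+b}(\kappa,\chi)\ \Longrightarrow\ (H^{a+b}(\kappa)\otimes\chi)^{K_m}[U^{-1}].
\end{equation}

Say that a $C[U]$-module has \emph{slopes $\geq h$} (resp.\ $>h$) if $U-a$ is bijective on it whenever $v(a)<h$ (resp.\ $v(a)\leq h$). Call $H$ \emph{$h$-split} if $H=H^{=h}\oplus H'$, where $H^{=h}$ is finite dimensional with eigenvalues of valuation $h$, and $H'$ has slopes $>h$. Some polynomial in $U$ then kills the first summand and is bijective on the second. It follows that $h$-split modules are closed under kernels, cokernels and extensions, and that $H\mapsto H^{=h}$ is exact on them.

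\begin{lemma}\label{lem.main}
For every $w\in W$ there is a perfect complex of $\Lambda$-modules $\bM_w$ with an action of $\cH$, with the following property. For any weight $\eta$ and nebentypus $\chi$, the module $H^i_w(\eta,\chi)$ is $h$-split for $h=v(\nu_w(\eta)(t))$, and
\[ H^i_w(\eta,\chi)^{=h}\cong H^i\bigl(\bM_w\otimes^L_{\Lambda,\nu_w(\eta)\chi}C\bigr). \]
This is $\cH$-equivariant when $s\in\Gamma^+$ acts on the left by $\nu_w(\eta)(s)^{-1}U_s$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.main}, assuming Lemma \ref{lem.main}]
Put $h=v(\nu(\kappa)(t))$. For $w\in W$, the difference $\nu_w(\kappa)-\nu(\kappa)$ is a non-negative combination of positive roots, and it vanishes exactly when $w\in W(\kappa)$. By Lemma~\ref{lem.main}, every term of (\ref{eq.bruhat}) is thus $h$-split, and those with $w\notin W(\kappa)$ have slopes $>h$. Applying $H\mapsto H^{=h}$ gives the spectral sequence for $\bM_w$.

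The cuspidal case follows by duality. Let $w_0$ and $w_M$ be the longest elements of the Weyl groups of $G$ and $M$. We have $\cV_\kappa^\vee\otimes\Omega^d(\log D)=\cV_{\kappa'}$ with $\kappa'-\delta=-w_M(\kappa-\delta)$, and by Serre duality $H^i_\cusp(\kappa)$ is the contragredient of $H^{d-i}(\kappa')$. For an admissible representation $\Pi$, the space $(\Pi\otimes\chi)^{K_m}[U^{-1}]$ equals $(\Pi_N\otimes\chi)^{T_0}$, and $\Pi_N$ is dual to the Jacquet module of $\Pi^\vee$ for the opposite Borel $B^-$ \cite[\S4]{casselman}. Under this duality $U_s$ is transposed to $U_{s^{-1}}$.

Now apply the case already proved to $B^-$ and $t^{-1}$, obtaining complexes $\bM^-_{w'}$. This replaces $\kappa',\delta,\rho$ by $w_0\kappa',w_0\delta,-\rho$. The elements which contribute for $\cV_{\kappa'}$ are therefore $w'=ww_Mw_0$ with $w\in W(\kappa)$. They have length $d-\ell(w)$, and the associated weight is $-\nu(\kappa)$. Define
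\[ \bM_{w,\cusp}=R\mathrm{Hom}_\Lambda(\bM^-_{ww_Mw_0},\Lambda)[-d], \]
with the transposed Hecke action and with $\Lambda$ acting through inversion on $T_0^c$. The dual of the spectral sequence for $\cV_{\kappa'}$ and $\chi^{-1}$ is the one required.
\end{proof}

The rest of the paper proves Lemma~\ref{lem.main}. We define $\bM_w$ by \'etale cohomology with coefficients in $\Lambda$. The spaces involved are not proper, but we show that Scholze's proof of finiteness and primitive comparison \cite{scholze} applies once $U$ is inverted. The specializations of $\bM_w$ then have Hodge--Tate decompositions, and a slope estimate shows that only one summand is ordinary. The estimate has the form conjectured in \cite[\S1.3]{bp-coleman}. It starts from the principle, used by Howe \cite{howe} for modular curves, that coherent classes placed in the cohomology of $\widehat\cO$ satisfy a slope bound because $U$ preserves a lattice there. We then sharpen this bound by an induction over all weights at once.

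Bruhat strata have been used to study $p$-adic cohomology in several earlier works: for vanishing theorems in \cite{cgj}, and for rational Eichler--Shimura theory in \cite{bcgp2,drw}. The last of these introduces pro-Kummer \'etale cohomology with such supports for $\mathrm{GSp}_4$. Caraiani, Newton and Rodr\'iguez Camargo have also announced work comparing the Betti and coherent Hida theories of Siegel varieties.

\section{Supports and proof of Lemma \ref{lem.main}}

\subsection{Choices and geometric input}\label{ss.choices}
Extend $(G,B,T)_C$ to a split reductive group $\cG$ over $\cO_C$ with a Borel pair. For $m\geq1$, let $\cG(m)$ be the affinoid subgroup of elements congruent to $1$ modulo $p^m$. Let $K_m$ be the group of $g\in G(\Q_p)\cap\cG(\cO_C)$ which lie in the Borel modulo $p^m$. The big cell is defined over $\Q_p$, so there is an Iwahori decomposition $K_m=N_m^-T_0N_0$. For $s\in\Gamma^+$,
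\[ sN_0s^{-1}\subset N_0,\qquad s^{-1}N_m^-s\subset N_m^-,\qquad t^{-1}N_m^-t\subset N_{m+1}^-. \]
The projection $k\mapsto\bar k\in T_0$ is a homomorphism modulo $T_0\cap\cG(m)$. Hence a nebentypus, or a $\Lambda$-module of finite cardinality, is a representation of $K_m$ for large $m$ and defines a local system at that level. We let $\Gamma$ act trivially on these coefficients.

All spaces are adic spaces over $C$, all group actions are on the left, and we trivialize $\Z_p(1)$. Let $Y_K$ be the quotient by $B\cap M$ of the automorphic $M/Z_s$-torsor on $X_K$, and let $\cL_\eta$ be the line bundle associated with the character $\eta$ of $B\cap M$. Write $\cL_{\eta,\chi}=\cL_\eta\otimes\chi$ and $Y_m=Y_{K_m}$. By Borel--Weil, the derived pushforward of $\cL_\kappa$ to $X_K$ is $\cV_\kappa$ when $\kappa$ is $M$-antidominant.

For every Shimura datum there is a Hodge--Tate period map $\varprojlim_KX_K\to G/P$, and it pulls back the tautological $M/Z_s$-torsor to the automorphic one; see \cite{dllz-rh}, \cite[\S4.4]{bp-coleman} and \cite[\S4]{rc}. Dividing by $B\cap M$ gives
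\[ \pi:\varprojlim_KY_K\longrightarrow\Fl:=G/B,\qquad \pi^*(G\times^B\eta)\cong\cL_\eta\otimes\widehat\cO. \]
Both are equivariant for $G(\Q_p)$ and for the prime-to-$p$ Hecke action, which is trivial on $\Fl$. For a $K_m$-stable open $V\subset\Fl$, the set $\pi^{-1}(V)$ descends to an open $Y_m(V)\subset Y_m$, which is quasi-compact if $V$ is.

Write $\Omega^j$ for the $j$-forms on $Y_m$ with log poles along the boundary. By Kodaira--Spencer, $\Omega^1_{X_K}(\log D)$ is the automorphic bundle of $\mathrm{Lie}\,G/\mathrm{Lie}\,P$. The relative cotangent bundle of $Y_K/X_K$ has weights $\Phi_M^+$. So $\Omega^j$ has a Hecke-equivariant filtration with graded pieces
\begin{equation}\label{eq.omega}
\cL_{\sigma_S},\qquad S\subset\Psi,\quad |S|=j,\quad \sigma_S:=\sum_{\beta\in S}\beta.
\end{equation}

Cohomology is taken on the Kummer \'etale site \cite{dllz-found}, or on the pro-Kummer \'etale site for completed sheaves. For vector bundles it agrees with coherent cohomology. For $p$-power torsion sheaves on quasi-compact opens of $Y_m$, it vanishes above a degree depending only on $\dim Y_m$. We need three further facts.

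\begin{enumerate}
\item[(G1)] \emph{Refining the cone decomposition does not change the cohomology of a vector bundle on an open of $Y_m$, and changes that of a locally free $\cO^+/p^n$-module by an almost isomorphism.} This is invariance under log blow-ups; see \cite[\S5]{shao}. (On the perfectoid cover of a toric chart, the second assertion is a base change of the acyclicity of toric modifications.)

\item[(G2)] \emph{Let $V_1\subset V_2$ be quasi-compact opens of $Y_m$ with $\overline{V_1}\subset V_2$, and let $A$ be an $\F_p$-local system. Then $H^i(V_2,A\otimes\cO^+/p)\to H^i(V_1,A\otimes\cO^+/p)$ has almost finitely generated image.} For $V_1=V_2=Y_m$ this is proved in \cite[Lemma 5.8]{scholze} and, with boundary, in \cite[\S6.2]{dllz-found}. Properness is used there only to choose a long nested sequence of finite families of affinoids with toric charts, each relatively compact in the next. Since $\overline{V_1}\subset V_2$, we may choose these families inside $V_2$ with the smallest covering $V_1$. The restriction maps on the $E_1$-terms of the successive \v{C}ech spectral sequences have almost finitely generated image by \cite[Lemma 5.6]{scholze} and \cite[\S6.1]{dllz-found}, and \cite[Lemma 5.4]{scholze} gives the assertion.

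\item[(G3)] \emph{Let $\mu$ be the projection from the pro-Kummer \'etale site of $Y_K$ to its Kummer \'etale site. There is an isomorphism $R\mu_*\widehat\cO\cong\bigoplus_j\Omega^j[-j]$ compatible with Hecke correspondences.} Indeed, the tower and its correspondences are defined over a finite extension of $\Q_p$. The Poincar\'e lemma therefore resolves $\widehat\cO$ functorially by $\cO\mathbb C_{\log}\otimes\Omega^\bullet$, and $R\mu_*\cO\mathbb C_{\log}=\cO$; see \cite[\S6]{scholze} and \cite[\S\S2--3]{dllz-rh}. The differentials vanish after applying $\mu_*$. The resulting isomorphism commutes with pullback and is Kummer \'etale local, so it also commutes with traces.
\end{enumerate}

From now on we pass to the colimit over cone decompositions, so that all Hecke correspondences act. By (G1), both (G2) and (G3) remain available. Complexes are taken in derived $\infty$-categories, so that cones and limits inherit the operators defined by pullback and trace.

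\subsection{The operator $U$}\label{ss.U}
For a closed $B$-stable subvariety $Z\subset\Fl$, put $Z(m)=\cG(m)\cdot Z$. This is a quasi-compact open, as the image of the flat map $\cG(m)\times Z\to\Fl$. It is $K_m$-stable because $\cG(m)$ is normalized by $\cG(\cO_C)$. For $s\in\Gamma^+$,
\begin{equation}\label{eq.tubes}
\begin{gathered}
s^{-1}Z(m)\subset Z(m),\qquad t^{-1}Z(m)\subset Z(m+1),\\
\overline{Z(m+1)}\subset Z(m),\qquad \textstyle\bigcap_mZ(m)=Z.
\end{gathered}
\end{equation}
For the first line, the Iwahori decomposition gives $Z(m)=(\cG(m)\cap N^-)\cdot Z$, and one conjugates the first factor. The statement on closures holds because $Z$ is proper and the closure of $\cG(m+1)$ lies in $\cG(m)$. For the last equality, integral equations of $Z$ have absolute value at most $|p|^m$ on $Z(m)$.

Let $K_m^s=K_m\cap sK_ms^{-1}$. Let $q,r:Y_{K_m^s}\to Y_m$ be the projection and the map induced by $s^{-1}$. An \emph{equivariant sheaf} on $Y_m(Z(m))$ is a sheaf $\cF$ with maps $r^*\cF\to q^*\cF$ over $q^{-1}Y_m(Z(m))$, multiplicative in $s\in\Gamma^+$, and with a commuting prime-to-$p$ Hecke structure. Its pullbacks to larger $m$ are again equivariant. Pullback by $r$ followed by the trace of $q$ defines $U_s$ on the cohomology of $Y_m(V)$, for any $K_m$-stable open $V\subset Z(m)$ with $s^{-1}V\subset V$. On sections at infinite level,
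\[ U_sf=\sum_{n\in N_0/sN_0s^{-1}}ns\cdot f. \]
Since $K_m/K_m^s=N_0/sN_0s^{-1}$ for every $m$, these operators commute with pullback in $m$, and $U_sU_{s'}=U_{ss'}$. Every map of complexes constructed below commutes with the prime-to-$p$ operators.

Let $C_w=BwB/B$, let $Z_w$ be its Zariski closure, and let $\partial_w=Z_w\setminus C_w$. For $1\leq k\leq m$, set
\[ \RG_w^{m,k}(\cF)=\fib\Bigl(\RG\bigl(Y_m(Z_w(m)),\cF\bigr)\to\RG\bigl(Y_m(Z_w(m)\cap\partial_w(k)),\cF\bigr)\Bigr). \]
This is cohomology with support in the part lying over $Z_w(m)\setminus\partial_w(k)$.

For $s=t$ we have $t^{-1}K_m^tt\subset K_{m+1}$, so $r$ lifts to $Y_{m+1}$. By (\ref{eq.tubes}), the same formula then defines a map $\RG_w^{m+1,k+1}\to\RG_w^{m,k}$. Its composites with restriction, in both orders, are $U$. Consequently all the restriction maps in $m$ and $k$ become isomorphisms on inverting $U$. The same applies without supports. The complexes
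\[ \bH_Z(\cF)=\RG\bigl(Y_m(Z(m)),\cF\bigr)[U^{-1}],\qquad \bH_w(\cF)=\RG_w^{m,k}(\cF)[U^{-1}] \]
are thus independent of $m$ and $k$. Taking $k=m$ shows $\bH_w=\fib(\bH_{Z_w}\to\bH_{\partial_w})$. We define
\[ H^i_w(\eta,\chi)=H^i\bigl(\bH_w(\cL_{\eta,\chi})\bigr). \]

To obtain (\ref{eq.bruhat}), note that $(Z\cup Z')(m)=Z(m)\cup Z'(m)$. The decreasing families $Z(m)\cap Z'(m)$ and $(Z\cap Z')(m)$ have the same intersection, so they are cofinal in each other by compactness of the constructible topology. Mayer--Vietoris and a colimit over $m$ give a triangle
\[ \bH_{Z\cup Z'}\to\bH_Z\oplus\bH_{Z'}\to\bH_{Z\cap Z'}. \]
Adding one cell at a time, we get a filtration of $\bH_\Fl(\cF)=\RG(Y_m,\cF)[U^{-1}]$ with graded pieces $\bigoplus_{\ell(w)=a}\bH_w(\cF)$. For $\cF=\cL_{\kappa,\chi}$, its spectral sequence is (\ref{eq.bruhat}).

\subsection{Primitive comparison and the complexes $\bM_w$}

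\begin{lemma}\label{lem.finite}
Let $A$ be a $\Lambda$-module of finite cardinality. Then $\bH_w(A)$ has finite cohomology groups, and
\[ \bH_w(A)\otimes_{\Z_p}\cO_C\longrightarrow\bH_w(A\otimes_{\Z_p}\cO^+) \]
is an almost quasi-isomorphism.
\end{lemma}

\begin{proof}
It suffices to prove this for $\bH_Z$ in place of $\bH_w$, and by d\'evissage we may assume $pA=0$.

Put $H=H^i(Y_m(Z(m)),A\otimes\cO^+/p)$. We first show that $H[U^{-1}]$ is almost finitely generated. The open $V=K_m\cdot Z(m+1)$ is a finite union of translates of $Z(m+1)$, so $\overline V\subset Z(m)$. As $t^{-1}Z(m)\subset V$, the operator $U$ factors through restriction to $Y_m(V)$. By (G2), $U(H)$ is almost finitely generated.

Let $J$ be the image of $H$ in $H[U^{-1}]$. It is isomorphic to $UJ$, a quotient of $U(H)$, so it is almost finitely generated. The submodules $U^aJ\subset J$ have the same elementary divisors as $J$, and hence $J/U^aJ$ is almost zero by \cite[Proposition 2.11(v)]{scholze}. So $J\to\bigcup_aU^{-a}J=H[U^{-1}]$ is an almost isomorphism, proving the claim.

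We now follow the proof of \cite[Theorem 5.1]{scholze}. Let $\cO^{\flat+}\subset\cO^\flat$ be the tilted structure sheaves, and choose $\varpi\in C^\flat$ with $\varpi^\sharp=p$, so that $\cO^{\flat+}/\varpi=\cO^+/p$. Put
\[ J_k=H^i\bigl(\bH_Z(A\otimes\cO^{\flat+}/\varpi^k)\bigr). \]
The operator $U$ commutes with Frobenius $\varphi$, with reduction and with multiplication by $\varpi$, because pullback and trace are natural for additive maps of sheaves. Thus we have reductions $J_{k+1}\to J_k$, maps $J_k\to J_{k+1}$ induced by $\varpi$, sequences $J_1\to J_{k+1}\to J_k$ exact in the middle, and compatible semilinear isomorphisms $\varphi:J_k\to J_{pk}$. Moreover $J_1$ is almost finitely generated. By \cite[Lemma 2.12]{scholze}, such a system is almost isomorphic to $(\cO_{C^\flat}/\varpi^k)^{r_i}$ with its standard structure, for some integer $r_i$.

Let $\bH^\flat=R\varprojlim_k\bH_Z(A\otimes\cO^{\flat+}/\varpi^k)$. Its cohomology is almost $\cO_{C^\flat}^{r_i}$, compatibly with $\varphi$. The Artin--Schreier sequences for $\cO^{\flat+}/\varpi^k$ identify $\bH_Z(A)$ with the fiber of $\varphi-1$ on $\bH^\flat$. This fiber is unchanged by inverting $\varpi$: the cone of $\bH^\flat\to\bH^\flat[1/\varpi]$ is $\bH_Z(A\otimes\cO^\flat/\cO^{\flat+})$, and $\varphi-1$ is an automorphism of the sheaf $\cO^\flat/\cO^{\flat+}$. On $(C^\flat)^{r_i}$, the map $\varphi-1$ is surjective with kernel $\F_p^{r_i}$. Hence $H^i(\bH_Z(A))=\F_p^{r_i}$, and its standard basis maps to an almost basis of $H^i(\bH^\flat)$. Reducing modulo $\varpi$ gives the comparison with $J_1$.
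\end{proof}

Let $\mathfrak r$ be the Jacobson radical of $\Lambda$, and let $\Lambda_n=\Lambda/\mathfrak r^n$. For a finite $\Lambda_n$-module $A$, we have
\[ \bH_w(\Lambda_n)\otimes^L_{\Lambda_n}A\cong\bH_w(A). \]
To see this, resolve $A$ by finite free modules and use the uniform bound on cohomological dimension. In particular $\bH_w(\Lambda_n)$ has finite Tor-amplitude. By Lemma~\ref{lem.finite} it has finite cohomology, so it is perfect, and these complexes are compatible with base change in $n$. Define
\[ S_w=\{\beta\in\Psi:w\beta\notin\Phi^+\},\qquad n_w=|S_w|,\qquad \bM_w=R\varprojlim_n\bH_w(\Lambda_n)[n_w]. \]
For $w\in W^M$ one has $n_w=d-\ell(w)$. By \cite[Tag 09AW]{stacks}, $\bM_w$ is perfect over $\Lambda$, and its base changes recover the terms of the limit. It inherits an action of $\cH$, with $s$ acting by $U_s$.

Let $\xi:\Lambda\to\cO_F$ be a character, where $F\subset C$ is finite over $\Q_p$, and let $A_n=(\cO_F/p^n)(\xi)$. Apply Lemma~\ref{lem.finite} to $A_n$ and take the derived tensor product with $\cO_C$ over $\cO_F\otimes_{\Z_p}\cO_C$. This operation commutes with $\bH_w$, again by the bound on cohomological dimension. We obtain $\cH$-equivariant almost quasi-isomorphisms, compatible in $n$,
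\begin{equation}\label{eq.special}
\bM_w[-n_w]\otimes^L_{\Lambda,\xi}\cO_C/p^n\longrightarrow\bH_w(A_n\otimes_{\cO_F}\cO^+).
\end{equation}

\subsection{Proof of Lemma \ref{lem.main} and concluding remarks}
We first compare $\bM_w$ with all the Hodge--Tate summands together.

\begin{lemma}\label{lem.lattice}
Let $\eta$ be a weight and $\chi$ a nebentypus. Put $\xi=(w\eta)\chi$ and $h=v((w\eta)(t))$. Then the cohomology groups of $\bH_w(\cL_{\eta,\chi}\otimes\Omega^j)$ are $h$-split for all $j$, and
\[ \bigoplus_jH^{i-j}\bigl(\bH_w(\cL_{\eta,\chi}\otimes\Omega^j)\bigr)^{=h}\cong H^{i-n_w}\bigl(\bM_w\otimes^L_{\Lambda,\xi}C\bigr). \]
This is $\cH$-equivariant when $s$ acts on the left by $(w\eta)(s)^{-1}U_s$.
\end{lemma}

\begin{proof}
\emph{Step 1: a lattice.} On the open set $wN^-B/B\supset C_w$, the bundle $G\times^B\eta$ has a nowhere vanishing section $e$ which is invariant under $wN^-w^{-1}$. The torus $T$ acts on $e$ by $w\eta$. The restriction of $e$ to $C_w$ is $N$-invariant, so $B$ acts on that restriction by $w\eta$.

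For $m\geq2$, let $V_m=Z_w(m)\setminus\overline{\partial_w(2)}$. By (\ref{eq.tubes}), this is a $K_m$-stable open containing the support $Z_w(m)\setminus\partial_w(1)$. We claim that, given $n\geq1$, for all large $m$ the section $e$ is defined on $V_m$ and
\begin{equation}\label{eq.cocycle}
(k\cdot e)/e\equiv(w\eta)(\bar k)\pmod{p^n\cO^+}\quad\textrm{on $V_m$, for all $k\in K_m$.}
\end{equation}
Indeed, the pairs $(k,y)$ at which $e$ and $k\cdot e$ are defined and the congruence holds form an open subset of $K_2\times\Fl$. This subset contains $T_0N_0\times C_w$. The sets $K_m\times(Z_w(m)\setminus\partial_w(2))$ are compact Hausdorff for the constructible topology on $\Fl$, and they decrease to a subset of $T_0N_0\times C_w$. So one of them lies in our open subset, which proves the claim.

Fix $m$ for which (\ref{eq.cocycle}) holds with $n=1$ and $\chi$ is defined on $K_m$. Then $\widehat\cO^+e\otimes_{\cO_C}\cO_C(\chi)$ is $K_m$-stable, so it descends to a lattice $\cL^+\subset\cL_{\eta,\chi}\otimes\widehat\cO$ on $Y_m(V_m)$. Let $\cF$ be the extension of $\cL^+$ by zero to $Y_m(Z_w(m))$.

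Let $s\in\Gamma^+$ act by $(w\eta)(s)^{-1}s$; this fixes $e$. If $y\in Z_w(m)$ and $s^{-1}y\in V_m$, then $y\in V_m$, because $s^{-1}$ preserves $\overline{\partial_w(2)}$. Hence $\cF$ is an equivariant sheaf for this normalized action. Write $u=(w\eta)(t)^{-1}U$ for the resulting operator. At a larger level $m'$ depending on $n$, the congruence (\ref{eq.cocycle}) shows that $e$ identifies $\cL^+/p^n$ over $V_{m'}$ with $A_n\otimes_{\cO_F}\cO^+$. This identification is equivariant and compatible with change of $n$. By excision and the independence of $m$ proved in \S\ref{ss.U},
\begin{equation}\label{eq.weight}
\RG_w^{m,1}(\cF/p^n)[u^{-1}]\cong\bH_w(A_n\otimes_{\cO_F}\cO^+).
\end{equation}

\emph{Step 2: its ordinary part.} Put
\[ Q=R\varprojlim_n\RG_w^{m,1}(\cF/p^n),\qquad Q^\ord=R\varprojlim_n\bigl(\RG_w^{m,1}(\cF/p^n)[u^{-1}]\bigr). \]
By (\ref{eq.special}), (\ref{eq.weight}) and the perfectness of $\bM_w$, the complex $Q^\ord$ is almost quasi-isomorphic to $\bM_w[-n_w]\otimes^L_{\Lambda,\xi}\cO_C$. So $Q^\ord[1/p]$ has finite dimensional cohomology. The eigenvalues of $u$ there are units, since $u$ and $u^{-1}$ both preserve a lattice.

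The fiber $Q'$ of $Q\to Q^\ord$ is derived $p$-complete, and $u$ is locally nilpotent on the cohomology of $Q'\otimes^L_{\Z_p}\F_p$. For any $b\in\cO_C$, the operator $1-bu$ is therefore invertible on $Q'\otimes^L_{\Z_p}\F_p$, and hence on $Q'$. This says that the cohomology of $Q'[1/p]$ has $U$-slopes $>h$. It follows that $H^i(Q[1/p])$ is $h$-split, with
\[ H^i(Q[1/p])^{=h}\cong H^{i-n_w}(\bM_w\otimes^L_{\Lambda,\xi}C). \]
Both statements persist after inverting $U$.

\emph{Step 3: Hodge--Tate decomposition.} The support defining $\RG_w^{m,1}$ is quasi-compact, so it lies in a quasi-compact open of $Y_m(V_m)$, and its complement in that open is again quasi-compact. Compute the cohomology with support on this pair. By (G1) we may fix a cone decomposition, and inverting $p$ commutes with cohomology. This gives $Q[1/p]=\RG_w^{m,1}(\cL_{\eta,\chi}\otimes\widehat\cO)$. By (G3) and the projection formula, there is a Hecke-equivariant decomposition
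\[ H^i(Q[1/p])[U^{-1}]=\bigoplus_jH^{i-j}\bigl(\bH_w(\cL_{\eta,\chi}\otimes\Omega^j)\bigr). \]
A direct summand of an $h$-split module is $h$-split, so Step 2 gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.main}]
Fix $w$ and $\chi$, and write $\sigma=\sigma_{S_w}$ and $h(\eta)=v(\nu_w(\eta)(t))$. The set $w\Psi$ contains exactly one root from each pair $\pm\alpha$, and $w\sigma$ is the sum of its negative members. Therefore
\[ w\sigma=w\delta-\rho,\qquad \nu_w(\eta)=w(\eta-\sigma). \]
If $S\subset\Psi$ differs from $S_w$, then $w(\sigma_S-\sigma)$ is a non-empty sum of positive roots. Thus
\begin{equation}\label{eq.gap}
h(\eta-\sigma+\sigma_S)\geq h(\eta)+1\qquad\textrm{for } S\neq S_w.
\end{equation}
Put $\mathcal E_j(\eta)=\cL_{\eta-\sigma,\chi}\otimes\Omega^j$. By Lemma~\ref{lem.lattice} applied to $\eta-\sigma$, the cohomology of $\bH_w(\mathcal E_j(\eta))$ is $h(\eta)$-split. By (\ref{eq.omega}), $\mathcal E_j(\eta)$ is filtered with graded pieces $\cL_{\eta-\sigma+\sigma_S,\chi}$ for $|S|=j$. The piece indexed by $S_w$ is $\cL_{\eta,\chi}$, and it occurs for $j=n_w$.

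For a real number $c\geq0$, consider the assertion
\[ (*_c)\qquad H^i_w(\eta,\chi)\textrm{ has slopes }\geq h(\eta)-c\textrm{ for all $i$ and all weights $\eta$.} \]
The case $j=0$ of Lemma~\ref{lem.lattice} gives $(*_c)$ for $c=-v((w\sigma)(t))$, a constant independent of $\eta$. Suppose that $(*_c)$ holds, put $c'=\max(0,c-1)$, and let $v(a)<h(\eta)-c'$. Then $U-a$ is invertible on $\bH_w(\mathcal E_{n_w}(\eta))$. By $(*_c)$ and (\ref{eq.gap}), it is also invertible on $\bH_w$ of every graded piece with $S\neq S_w$. So it is invertible on $\bH_w$ of the remaining piece, $\cL_{\eta,\chi}$. This proves $(*_{c'})$, and after finitely many steps we reach $(*_0)$.

By $(*_0)$ and (\ref{eq.gap}), all graded pieces with $S\neq S_w$ contribute only slopes $>h:=h(\eta)$. Hence $\bH_w(\mathcal E_j(\eta))$ has no cohomology of slope $h$ when $j\neq n_w$. For $j=n_w$, the long exact sequences of the filtration show that $H^i_w(\eta,\chi)$ is $h$-split, and that
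\[ H^i_w(\eta,\chi)^{=h}\cong H^i\bigl(\bH_w(\mathcal E_{n_w}(\eta))\bigr)^{=h}. \]
Lemma~\ref{lem.lattice} for $\eta-\sigma$, in degree $i+n_w$, identifies the right side with $H^i(\bM_w\otimes^L_{\Lambda,\nu_w(\eta)\chi}C)$. All of these maps are Hecke-equivariant, and the normalizing character is $w(\eta-\sigma)=\nu_w(\eta)$.
\end{proof}

\begin{remark}
Take $\cF=\Lambda_n$ in the filtration of \S\ref{ss.U} and pass to the limit. This exhibits the complexes $\bM_w[-n_w]$ as the constituents of a filtration on the ordinary $\Lambda$-adic \'etale cohomology of the flag bundle. Lemma~\ref{lem.main} is thus an analog, for any Shimura datum, of the specializations of Ohta's $\Lambda$-adic Eichler--Shimura isomorphism \cite{ohta}.
\end{remark}

\begin{remark}
The flag bundle is needed because $\kappa-\sigma_{S_w}$ can fail to be $M$-antidominant when $\kappa$ is near a wall of $M$, as happens for scalar weights. There is then no automorphic bundle of that lowest weight on $X_K$, whereas the line bundle on $Y_K$ always exists. It is also what allows the induction on $(*_c)$ to range over all weights.
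\end{remark}

\begin{remark}\label{rem.limits}
The complexes $\bM_w$ are integral, and the proof of Lemma~\ref{lem.lattice} identifies their specializations over $\cO_C$, up to almost isomorphism, with the ordinary cohomology of the lattices $\cL^+$. The comparison with classical coherent cohomology, however, is made after inverting $p$. We do not compare torsion with the coherent cohomology of an integral model when one exists. Nor do we prove the sharp bounds on the amplitude of the complexes that are known in the Siegel case \cite{bp-siegel}.
\end{remark}

\end{document}
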